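\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\B}{\mathscr{B}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\Hp}{\mathscr{H}^+}
\newcommand{\dbar}{\bar\partial}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title[A non-vanishing result for instantons of every rank]{A non-vanishing result for instantons of every rank, and $SU(N)$ representations of knot groups}
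\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Daemi and Xie asked whether the group of a non-trivial knot has, for each $N\geq 2$, a non-abelian representation in $SU(N)$ for which the eigenvalues of a meridian are equally spaced on the circle. We prove that it does, for knots in any integral homology sphere. We also show that a $PU(N)$ bundle over a closed oriented three-manifold has a flat connection if and only if it is trivial on all embedded two-spheres. Both statements were known for $N=2,3$. They follow from existence results for instantons, which we prove by induction on the rank with a cobordism of $U(N)$ monopoles.
\end{abstract}
\maketitle
\subsection*{MSC 2020:} 57R57, 57K10, (57K31, 57K41, 58D27)

\section*{Introduction}
Kronheimer and Mrowka \cite{KM2} proved that the group of a non-trivial knot in $S^3$ has a non-abelian representation in $SU(2)$ with traceless meridian. In their work on Kronheimer's higher rank instanton invariants \cite{K}, Daemi and Xie \cite{DX} asked for the analogue in $SU(N)$: is there a representation with non-abelian image that sends a meridian to a scalar multiple of
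\begin{equation}\label{clock}
\diag(1,\zeta,\dots,\zeta^{N-1}),\qquad \zeta=e^{2\pi i/N}\ ?
\end{equation}
Daemi, Iida and Scaduto \cite{DIS} settled the case $N=3$. They also determined which $PU(3)$ bundles on a three-manifold are flat, extending another result of Kronheimer and Mrowka. A solution for $N$ gives one for all multiples of $N$, and to our knowledge $N=5$ was the first undecided case. The proofs in ranks two and three use the structure of the instanton Floer homology of a circle times a surface in that rank.

We answer the question for all $N$ (Theorem \ref{knots}), and we determine the flat $PU(N)$ bundles on closed oriented three-manifolds for all $N$ (Theorem \ref{flat}). Behind both results lies the fact that a non-zero Seiberg--Witten invariant forces instantons of every rank to exist, with an energy bound that is independent of the metric (Theorem \ref{existence}). Floer homology is not used.

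Our starting point is Zentner's proof that a Casson-type instanton invariant vanishes \cite{Z1}. He couples the instantons to a spinor, arranges that the normal index is positive and that there are no other reducible solutions, and uses holonomy perturbations to obtain a null-cobordism. We apply this argument to instantons of rank $r$, which occur among the monopoles of rank $r+1$ as direct sums with a Seiberg--Witten solution. If there were no instantons of rank $r+1$, those of rank $r$ would be null-homologous. So non-vanishing passes from each rank to the next.

The monopole cobordism is due to Pidstrigach and Tyurin \cite{PT} and Okonek and Teleman \cite{OT}, and was developed by Feehan and Leness \cite{FL1,FL2}. The choice of data that puts the relevant reducibles in the top Uhlenbeck level appears in \cite{FKLM}. Zentner \cite{Z2} set up the higher rank version and gave evidence that $U(n)$ monopoles with $n\geq 2$ do not contribute. Reduction of the rank on algebraic surfaces is due to Mochizuki \cite{M}. The passage from three-manifolds to symplectic four-manifolds is that of \cite{KM1}.

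The usual obstacle in this program is the presence of reducibles in lower Uhlenbeck levels, which is the reason for the gluing hypothesis in \cite{FL2}. We need no gluing theorem. Reducibles with vanishing homology class are removed by large perturbations, and so are the $U(n)$ monopoles. Cohomology classes are represented by jumping loci of a small number of Dirac operators, which keeps the cut-down cobordism compact. For knots we use a second basic class, whose reducibles lie in lower levels but are missed by the divisors associated to a capped-off Seifert surface.

\section{Moduli spaces of instantons and monopoles}
In Sections 1 and 2, $X$ is a closed connected oriented four-manifold with $H_1(X;\Z)=0$ and $b^+\geq 2$. We put $\chi_h=(1+b^+)/2$ and identify $H^2$ with $H_2$. Let $\Hp$ be the space of harmonic self-dual forms, and $a^+\in\Hp$ the projection of a class $a$. The metric is assumed to be \emph{generic}, meaning that $a^+\neq0$ for all non-zero integral classes $a$. Such metrics are dense \cite[Section 4.3]{DK}. We fix $p>4$ and a $Spin^c$ structure $\mathfrak s$ with a $Spin^c$ connection and spinor bundles $S^\pm$. The (co)homology of configuration and moduli spaces has rational coefficients.

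\subsection{The configuration space}
A \emph{type} is a triple $\alpha=(n,\xi,c)$ with $n\geq1$, $\xi\in H^2(X;\Z)$ and $c\in\Z$. It is \emph{coprime} if no prime factor of $n$ divides $\xi$. Its discriminant is
\[
\Delta(\alpha)=2nc-(n-1)\xi^2 .
\]
A configuration of type $\alpha$ and \emph{level} $\ell\geq 0$ is a pair $x=(A,\Psi)$ of class $L^p_1$. Here $A$ is a unitary connection in a bundle $E$ of rank $n$ with $c_1=\xi$ and $c_2=c-\ell$, and $\Psi$ is a section of $S^+\otimes E$. The gauge group consists of all unitary automorphisms of class $L^p_2$. Let $\B_\alpha$ be the set of gauge equivalence classes of configurations of all levels.

Let $V(x)\subseteq E$ be the smallest parallel subbundle for which $\Psi$ is a section of $S^+\otimes V(x)$. The stabiliser of $x$ is trivial if and only if $V(x)=E$.

Define $\mu(\Psi)\in\Lambda^+\otimes\mathfrak u(E)$ by $\langle F,\mu(\Psi)\rangle=\langle F\cdot\Psi,\Psi\rangle$, where the dot is Clifford multiplication. Our monopole map is
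\[
\F(A,\Psi)=\bigl(D_A\Psi,\ F_A^+-\mu(\Psi)\ \bmod\ i\Hp\cdot\id_E\bigr).
\]
The curvature equation thus reads $F_A^+=\mu(\Psi)+\eta\id$ for some $\eta\in i\Hp$. Zeros of $\F$ with $\Psi=0$ are called \emph{instantons}. For these, $\det A$ has harmonic curvature and the induced $PU(n)$ connection is anti-self-dual, with energy (normalised as the instanton number)
\begin{equation}\label{chernweil}
\kappa(A)=\Delta(\alpha)/2n-\ell\ \geq\ 0 .
\end{equation}

\subsection{Holonomy perturbations}\label{perturbations}
We adapt the perturbations of \cite{K,Z1}. Let $B\subset X$ be a ball, and let $q_t:B\to X$, $t\in[0,1]$, be a smooth family of open embeddings with $q_0$ the inclusion. If $q_1=q_0$, the holonomy around the loops $t\mapsto q_t(y)$, multiplied by a function with compact support in $B$, is a section $h$ of $\End E$. For any $q$, take the value of $\Psi/(1+\abs\Psi^2)^{1/2}$ at $q_1(y)$, contract it with a compactly supported section of $(q_1^*S^+)^*$, and transport the result back to $y$. This gives a section $\psi$ of $E$. We fix a countable dense set of such data and obtain sections $h_1,h_2,\dots$ and $\psi_1,\psi_2,\dots$, defined for configurations of all types.

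Each of these is a smooth equivariant map from $C^0$ configurations to $C^0$ sections. It is bounded, and so is each of its derivatives. At every point the $\psi_i$ span $V(x)$, and the $h_i$ span the algebra generated by the holonomy group.

A perturbation \emph{of the first kind} is a finite sum of terms $\omega\otimes[h_i,h_j]$ in the curvature equation. One \emph{of the second kind} is a finite sum of terms $\omega\otimes\psi_i$ in the Dirac equation and terms $\omega\otimes\psi_i\psi_j^*$ or $\omega\otimes\Pi_j$ in the curvature equation, where
\[
\Pi_j=H_j(1+H_j)^{-1},\qquad H_j=j\sum_{i\leq j}\psi_i\psi_i^* .
\]
The coefficients $\omega$ are $L^p$ sections of $S^-$ or $\Lambda^+\otimes\C$, and in the curvature equation we project to $\Lambda^+\otimes\mathfrak u(E)$. Perturbations have compact derivatives, because $L^p_1\subset C^0$ is compact. The $\Pi_j$ increase pointwise to the orthogonal projection $\Pi_V$ onto $V(x)$.

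At a given $x$, perturbations of the second kind vanish on $V^\perp$ and take all possible values on $V$. Those of the first kind are trace-free on every parallel subbundle. If $A$ is irreducible on $V^\perp$, they take all trace-free values there. Suppose that $x$ solves a perturbed equation and that $G\subseteq V^\perp$ is parallel and non-zero. Taking the trace over $G$ and projecting to $\Hp$ gives
\begin{equation}\label{slope}
\eta=-2\pi i\,c_1(G)^+/\rk G .
\end{equation}
As the metric is generic, \emph{$A$ is irreducible on $V^\perp$ if the type of $V^\perp$ is coprime.}

\subsection{Compactness}\label{compactness}
We say that $x_i\to x$ \emph{away from} a finite set $S\subset X$ if, after bundle isomorphisms over $X\setminus S$, the sequence converges weakly in $L^p_1$ on compact subsets. The points $y$ whose path $q_t(y)$ meets $S$ lie on finitely many curves. So the sections $h_j,\psi_j$ then converge almost everywhere, both on $X$ and on any embedded surface, and all perturbations converge in $L^p$.

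The gauge invariant functions
\begin{equation}\label{invariants}
\int_X\tr h_i,\qquad \int_X\langle\psi_i,\psi_j\rangle
\end{equation}
separate the points of $\B_\alpha$. Indeed, the second family determines the inner products of all vectors obtained by transporting components of $\Psi$ to a base point. Hence it determines $(V,A|_V,\Psi)$. The first family determines the character of the holonomy representation, and hence $A|_{V^\perp}$ as well. We give $\B_\alpha$ the metrisable topology defined by these functions.

\begin{proposition}\label{bounds}
Consider the configurations of type $(n,\xi,c)$ which satisfy
\[
D_A\Psi=Q_0,\qquad F_A^+=\mu(\Psi)+\eta\id+Q_1,\qquad \norm{Q_0}_{L^p}+\norm{Q_1}_{L^p}\leq C
\]
with $\eta\in i\Hp$. If $n=1$, require also $\abs\eta\leq C$. Then $\abs\eta$, $\norm\Psi_{L^\infty}$ and $\norm{F_A^+}_{L^p}$ have a bound that does not depend on $c$. These configurations form a compact subset of $\B_\alpha$. Every sequence of them has a subsequence of constant level $\ell$ which converges away from a set $S$, with a limit of level at least $\ell+\abs S$.
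\end{proposition}
\begin{proof}
Let $H$ be the orthogonal projection onto $i\Hp\cdot\id$. Then $HF_A^+$ is determined by $\xi$, and $(1-H)F_A^+=(1-H)(\mu(\Psi)+Q_1)$. The Weitzenb\"ock formula gives
\[
\norm{\nabla_A\Psi}^2_{L^2}+\norm{(1-H)\mu(\Psi)}_{L^2}^2\leq C'(1+\norm\Psi_{L^4}^2).
\]
For $n\geq2$, the trace-free part of $\mu(\Psi)$ is pointwise at least a constant times $\abs\Psi^2$ \cite[Section 1]{Z2}. So $\Psi$ is bounded in $L^4$, and therefore $\eta$ is bounded. For $n=1$ the bound on $\eta$ gives the same inequality without the factor $1-H$.

Now pair the Weitzenb\"ock formula with $\Phi=(1-t/\abs\Psi)_+\Psi$ for $t>0$. The quartic term is non-negative, and $\langle\nabla\Psi,\nabla\Phi\rangle\geq\abs{\nabla\Phi}^2$. By Kato's inequality,
\[
\int\abs{d(\abs\Psi-t)_+}^2\leq C'\int_{\abs\Psi>t}\bigl(\abs{Q_0}^2+(1+\abs{Q_1})\abs\Psi^2\bigr).
\]
Since $p>4$, De Giorgi iteration bounds $\Psi$ in $L^\infty$. Hence $F_A^+$ is bounded in $L^p$.

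The Chern--Weil formula now bounds the level and $\norm{F_A}_{L^2}$. The last assertion, for the connections, is Uhlenbeck's compactness and removal of singularities for connections with $F_A^+$ bounded in $L^p$ \cite{U1,U2}; compare \cite[Proposition 3.5]{K} and \cite[Section 2.5]{Z1}. The spinors converge away from $S$ by elliptic estimates. The limit spinor is bounded, so its Dirac equation holds weakly across $S$, and it is of class $L^p_1$. The bound on $Q_0,Q_1$ survives weak limits.
\end{proof}

We shall use two complements. First, parallel subbundles $G_i$ of fixed rank along such a sequence have, after passing to a subsequence, a parallel limit $G$ with $c_1(G_i)=c_1(G)$ for large $i$. This holds because their projections converge locally uniformly on $X\setminus S$. If $G_i\supseteq V(x_i)$ then $G\supseteq V(x)$. Second, if solutions of a perturbed equation converge without change of level, then they converge in $L^p_1$ modulo gauge, by the elliptic estimate in Coulomb gauge.

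\subsection{Null moduli spaces}\label{nullsection}
A \emph{perturbation space} is a non-zero finite-dimensional oriented Euclidean space $W$ with a linear map, not necessarily injective, to the space of perturbations. We write $S^W=W\cup\{\infty\}$. There are two moduli problems to consider.
\begin{enumerate}
\item For a coprime type $\alpha$ and $W$ of the first kind, $I_\alpha(W)\subset\B_\alpha\times W$ is the set of $(x,v)$ with $\Psi=0$ and $\F(x)+v(x)=0$.
\item For $W$ of the second kind, $S_e(W)$ is the set of solutions $(x,v)$ of type $(1,e,0)$ with a prescribed value $\eta\neq-2\pi i e^+$. These are perturbed Seiberg--Witten solutions for $\mathfrak s\otimes L_e$, where $c_1(L_e)=e$.
\end{enumerate}
Write $M(W)$ for either space. By \eqref{slope}, all its points are irreducible: in (1) the connection is irreducible, and in (2) the spinor is non-zero. Let $B^*$ be the Banach manifold of irreducible connections, respectively configurations, of level zero modulo gauge. The projection $v:M(W)\to W$ is proper by Proposition \ref{bounds}, so it extends to the one-point compactification $M(W)^+$.

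\begin{definition}
A \emph{cutting map} is a pointed map $g:M(W)^+\to S^W$ which is homotopic to $\phi\circ v$ for some pointed map $\phi:S^W\to S^W$ of non-zero degree. The moduli problem is \emph{null} if, for some $W$, there is a cutting map without zeros. In case (1) we then say that $\alpha$ is null.
\end{definition}

A cutting map without zeros is null-homotopic. We shall often use Borsuk's theorem: for a map from a metrisable space to a sphere, every homotopy of its restriction to a closed subset extends.

A cutting map can be \emph{enlarged} from $W$ to $W\oplus W'$. To do so, extend the homotopy from $\phi\circ v$ to $g$ over the part $\abs{v'}\leq1$ of $M(W\oplus W')$, and take the smash product with $v'$, collapsing $\abs{v'}\geq1$. This does not change the zero set. Consequently finitely many null problems of the same kind can be treated with one space $W$ and, after multiplying degrees, one map $\phi$.

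The following facts are immediate from the definition and \eqref{chernweil}.
\begin{itemize}
\item If $\alpha$ is not null, there is an instanton of type $\alpha$ in some level, and $\Delta(\alpha)\geq0$.
\item If $(n,\xi,c)$ is null, so is $(n,\xi,c-1)$.
\item The type $(1,\xi,0)$ is not null, since $I_\alpha(W)=W$ in this case.
\item Tensoring with a line bundle with harmonic curvature preserves nullity, since its holonomy can be absorbed in the coefficients $\omega$. So nullity depends only on $n$, $\xi\bmod n$ and $\Delta$.
\end{itemize}

Let $U\subseteq M(W)$ be the open set of points of level zero at which the equation is transverse. It is a manifold, oriented by a trivialisation of the determinant line bundle \cite{D}. Suppose that all zeros of $g$ have level zero. After an enlargement they lie in $U$. The pull-back of the generator of $H^*(S^W,S^W\setminus0)$ is then Poincar\'e dual to a homology class in $U$. We denote its image in $H_*(B^*)$ by $[g]$. A further enlargement pushes the class in $U$ forward to the larger manifold.

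\begin{lemma}\label{removal}
If $[g]=0$, then the moduli problem is null.
\end{lemma}
\begin{proof}
We first enlarge $W$ so that the class vanishes in $U$. Choose a finite simplicial pair $(C,C_0)$, a map $C_0\to U$ and an extension $C\to B^*$, such that the class is the image of a cycle in $C_0$ which bounds in $C$. In case (1) we may assume that all determinant connections along $C$ have harmonic curvature.

Near the image of $C$, finitely many of the sections $[h_i,h_j]$, respectively $\psi_i$, span $\mathfrak{sl}(E)$, respectively $E$, at every point. Let $\mathscr P$ be the Banach space of coefficients of the corresponding perturbations. The solutions with parameter in $W\oplus\mathscr P$ form a bundle $\mathscr U$ of affine spaces over a neighbourhood of this image. So the map on $C_0$ extends to a lift $C\to\mathscr U$.

The projection $\mathscr U\to\mathscr P$ is Fredholm. Hence there is a finite-dimensional subspace $\mathscr P_0$ such that $\mathscr U\to\mathscr P/\mathscr P_0$ is a submersion along the lift. Approximate $C\to\mathscr P/\mathscr P_0$ by a piecewise linear map which still vanishes on $C_0$, and lift the approximation through the submersion, relative to $C_0$. The new lift lies in the transverse part of $M(W\oplus\mathscr P_1)$ for some finite-dimensional $\mathscr P_1\supseteq\mathscr P_0$.

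After this enlargement, $g$ induces zero on the reduced rational \v Cech cohomology of the compact metrisable space $M(W)^+$. By continuity of \v Cech cohomology, $g$ factors up to homotopy through a map from a finite complex with the same property. By Serre's finiteness theorem, that map is torsion in stable cohomotopy. Suspension amounts to adding a summand to $W$ which acts trivially. So a suspension of $g$, followed by a map of non-zero degree, is null-homotopic.
\end{proof}

In case (2) we have $B^*\simeq\mathbb{CP}^\infty$, and $[v]$ is the class which defines the Seiberg--Witten invariant. Hence:

\begin{corollary}\label{swnull}
If the Seiberg--Witten invariant of $\mathfrak s\otimes L_e$ is zero, then $S_e$ is null.
\end{corollary}

\subsection{Cohomology classes}
Let $\E$ be a family of bundles with connection on $X$. Its \emph{point classes} are the Chern classes $c_j(\E_y)$, for $y\in X$ and $j\geq1$. Its \emph{index classes} are the classes $c_j(-\ind D_{\E\otimes L})$, where $L$ is a line bundle on $X$.

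\begin{lemma}\label{spanning}
Let $\mathscr G$ be the gauge group of a bundle of rank $r$. Then $R=H^*(B\mathscr G)$ is spanned by products of any number of point classes with at most $r-1$ index classes.
\end{lemma}
\begin{proof}
By Thom's theorem, $R$ is generated by the K\"unneth components of $c_1(\E),\dots,c_r(\E)$; see \cite[Section 2]{AB}. By induction on the degree, it suffices to work modulo the ideal $J$ generated by the point classes.

Let $a_j\in R^{2j}\otimes H^2(X)$ and $b_j\in R^{2j}$ be the components of $\ch(\E)$ along $H^2(X)$ and $H^4(X)$. Then $R/J$ is generated by the components of $a_1,\dots,a_{r-1}$ and by $b_1,\dots,b_{r-2}$. For $j>r$ the polynomial $\ch_j(c_1,\dots,c_r)$ has no linear term. So modulo $J$ we have $a_j=0$ for $j\geq r$, and $b_j$ is a polynomial in the components of the $a_i$ for $j\geq r-1$. Put $a(z)=\sum_{j\geq1}(-1)^j(j-1)!\,a_jz^j$, and define $b(z)$ likewise. The families index theorem gives
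\[
\sum_jc_j(-\ind D_{\E\otimes L})z^j=\exp\bigl(b(z)+a(z)\cdot\lambda\bigr)\pmod J,
\]
where $\lambda=c_1(L)+\frac12c_1(\mathfrak s)$.

Let $\Lambda$ be a linear form on one graded piece of $R/J$ which kills all products of at most $r-1$ index classes. Then
\[
\Lambda\Bigl(\exp\sum_{i=1}^{r-1}\bigl(b(z_i)+a(z_i)\cdot\lambda_i\bigr)\Bigr)=0
\]
as a polynomial in the $z_i$ and $\lambda_i$. Take the $z_i$ distinct and non-zero, and differentiate repeatedly in the $\lambda_i$ at zero. By Vandermonde's determinant, $\Lambda(f\exp\sum_ib(z_i))=0$ for every polynomial $f$ in the components of $a_1,\dots,a_{r-1}$. The factors involving $b_j$ with $j\geq r-1$ can be absorbed in $f$. What remains is
\[
\Lambda\Bigl(f\exp\sum_{j=1}^{r-2}(-1)^j(j-1)!\,b_j\sum_iz_i^j\Bigr)=0 .
\]
These power sums are algebraically independent, so $\Lambda=0$.
\end{proof}

\section{The cobordism of $U(N)$ monopoles}

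\subsection{Index computations and the statement}
We now assume that $X$ has simple type, so that all basic classes have zero-dimensional Seiberg--Witten moduli spaces. We also assume that $SW(\mathfrak s)\neq0$, and put $k=c_1(\mathfrak s)$. A class $e$ is called \emph{essential} if $k+2e$ is basic.

Let $N=r+1\geq2$, and consider the types
\[
\alpha=(N,\xi,c),\qquad \alpha_e=(r,\ \xi-e,\ c-e\cdot\xi+e^2).
\]
The sum of $L_e$ and a bundle of type $\alpha_e$ has type $\alpha$, with the same level. By the index theorem, the Dirac operator coupled to a bundle $E$ has complex index $\chi_h\rk E+\ch_2(E)+\frac12k\cdot c_1(E)$. The operator $d^*\oplus d^+$ coupled to $E$ has complex index $-2\chi_h\rk E-2\ch_2(E)$. So the expected real dimension of the monopoles of type $\alpha$ drops by $4N-2$ with each level. That of the instantons of type $\alpha_e$ and level $\ell$ is
\begin{equation}\label{dimension}
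2\Delta(\alpha_e)-4r\ell-2(r^2-1)\chi_h .
\end{equation}

Consider a monopole of level zero with $E=L_0\oplus E'$ and $V=L_0$. Its stabiliser is the circle acting on $E'$. The part of the deformation operator on which this circle acts non-trivially is, up to a compact operator, the sum of the two operators above coupled to $E'$. Its complex index is
\begin{equation}\label{P}
P=\frac{\Delta(\alpha_0)-\xi^2}{2r}+\frac{k\cdot\xi}2-r\chi_h .
\end{equation}
Direct calculation gives
\begin{align}
\Delta(\alpha_e)&=\Delta(\alpha_0)-2e\cdot\xi+Ne^2,\label{neighbour}\\
\Delta(\alpha)&=\Delta(\alpha_0)+2P-k\cdot\xi+2r\chi_h.\label{step}
\end{align}

\begin{theorem}\label{cobordism}
Suppose that $\alpha$ and $\alpha_0=(r,\xi,c)$ are coprime, that $\alpha_0$ is not null, that $(r,\xi,c-1)$ is null, and that $P\geq1$.
\begin{enumerate}
\item[(a)] If $\Delta(\alpha_e)<0$ for all essential $e\neq0$, then $\alpha$ is not null.
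\item[(b)] Let $\Sigma_1,\dots,\Sigma_{P-1}\subset X$ be disjoint connected surfaces of genus $\gamma$ in a homology class $\Sigma$, where $\xi\cdot\Sigma=-Nd$ for an integer $d\neq0$. Give each $\Sigma_i$ a complex structure and a line bundle $G_i$ of degree $\gamma-1+d$ with a unitary connection. Suppose that every essential $e\neq0$ with $\Delta(\alpha_e)\geq0$ satisfies
\[
e\cdot\Sigma=-d,\qquad \alpha_e\text{ is coprime},\qquad \Delta(\alpha_e)<P-1 .
\]
Then there is an instanton $A$ of type $\alpha$, in some level $\ell$, such that the operator $\dbar_{A,i}$ on $E|_{\Sigma_i}\otimes G_i$ has non-zero kernel for all but at most $\ell$ values of $i$.
\end{enumerate}
\end{theorem}

The operators $\dbar_{A,i}$ have index zero. The proof occupies the rest of this section. We treat both parts together, and we assume that the conclusion fails.

In case (b) there is then $\delta>0$ with the following property. The conclusion also fails for all connections with $\norm{\F(A,0)}_{L^p}<\delta$, even if terms of order zero and of supremum norm less than $\delta$ are added to the $\dbar_{A,i}$. This follows from Proposition \ref{bounds}, because each point of the set $S$ lies on at most one $\Sigma_i$.

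We shall use continuous maps $g:\B_\alpha\times W\to S^W$ which equal $\infty$ for large $\abs v$. For such a map the set
\[
Z(g)=\{(x,v)\mid \F(x)+v(x)=0,\ g(x,v)=0\}
\]
is compact. We call its points \emph{reducible} if $\rk V(x)<N$.

\subsection{Reducibles of rank at most one}
Let $W=W_1\oplus W_2$, with $W_1$ of the first kind and $W_2$ of the second. Consider the closed set of solutions of $\F+v=0$ with $\rk V\leq1$. It consists of the piece $I_\alpha(W_1)\times W_2$, where $\Psi=0$, and of pieces $R_e$, where $V\cong L_e$. Each piece is open and closed in this set. This follows from Section \ref{compactness}, since the connections in $I_\alpha(W_1)$ are irreducible.

On $R_e$ the equations decouple, because \eqref{slope} fixes $\eta=-2\pi i(\xi-e)^+/r$. This differs from $-2\pi ie^+$, as $\xi\neq Ne$. So there is a continuous map $R_e\to S_e(W_2)$, and
\[
R_0=I_{\alpha_0}(W_1)\times S_0(W_2).
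\]
Let $\mathscr E$ be the finite set of classes $e$ for which $R_e$ has a point with $v=0$. It does not depend on $W$, and $\Delta(\alpha_e)\geq0$ for $e\in\mathscr E$.

Choose $W_1$ and $\phi_1$ which exhibit the nullity of $(r,\xi,c-1)$, and in case (a) also that of $\alpha$. By Borsuk's theorem, $\phi_1\circ v_1$ is homotopic on $I_{\alpha_0}(W_1)^+$ to a cutting map $g_1$ which equals $\infty$ on all positive levels. Enlarge $W_1$ so that the zero set $Z_1$ of $g_1$ lies in the transverse part. Lemma \ref{removal} gives
\begin{equation}\label{nonzero}
[g_1]\neq0 .
\end{equation}
By Corollary \ref{swnull}, we can choose $W_2$ and $\phi_2$ which exhibit the nullity of $S_e$ for all inessential $e\in\mathscr E$. We also arrange that $S_0(W_2)$ is transverse along $v_2=0$.

Only the degrees of the $\phi_i$ matter. So we may assume that they equal $\infty$ outside balls which are so small that, over their product, $R_e$ is empty for $e\notin\mathscr E$ and, in case (b), the perturbations have norm less than $\delta$. We may also assume that $\phi_2$ has non-degenerate zeros, situated at regular values of $S_0(W_2)\to W_2$. The zero set $Z_2$ of $\phi_2\circ v_2$ in $S_0(W_2)$ is then finite, with signed count $\pm\deg\phi_2\cdot SW(\mathfrak s)\neq0$.

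Start from the map $\phi_1(v_1)\wedge\phi_2(v_2)$ on $\B_\alpha\times W$, and deform it on the pieces as follows. On $R_e$, for inessential $e\in\mathscr E$, deform the second factor to $\infty$. On $R_0$, deform the first factor to $g_1$. In case (a), deform the first factor to $\infty$ on the piece $\Psi=0$. Keep the map fixed on the remaining pieces. After pushing values near $\infty$ into $\infty$ when $\abs v$ is large, these homotopies are constant for $\abs v\geq C$. Extend them by Borsuk's theorem, relative to $\abs v\geq C$.

We obtain a map $g$ for which every point of $Z(g)$ with $\rk V\leq1$ is of one of three sorts:
\begin{enumerate}
\item[(R1)] a point of $Z_1\times Z_2\subset R_0$, which has level zero;
\item[(R2)] in case (b) only, a point of $R_e$ with $e\neq0$ essential and $\Delta(\alpha_e)\geq0$;
\item[(R3)] in case (b) only, a point with $\Psi=0$ and $\norm{\F(x)}_{L^p}<\delta$.
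\end{enumerate}
At all of these points the connection is irreducible on $V^\perp$.

\subsection{Reducibles of higher rank}
\begin{lemma}\label{higher}
One can add parameters $s\in\R$ to $W$, acting by perturbations of the second kind, and equations $s=\beta(x)$ to $g$, so that the reducibles in $Z(g)$ are exactly the previous points \textup{(R1)--(R3)}. The functions $\beta$ vanish near these points.
\end{lemma}
\begin{proof}
Let $2\leq n<N$, and suppose that $Z(g)$ has no points with $2\leq\rk V<n$. We remove the points with $\rk V=n$. A limit of such points has a parallel subbundle $G\supseteq V$ of rank $n$. It cannot have $\rk V\leq1$, since the connection on $V^\perp$ would be reducible. So these points form a compact set, on which $c_1(V)$ takes values in a finite set $\mathscr T$.

As $b^+\geq2$, there are arbitrarily large $\tau\in i\Hp$ which lie on none of the lines $i\R a^+$, $a\in H^2(X;\Z)$. Let $Y$ be the set of $(x,v,s)$, with $s\in[0,1]$, such that
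\[
\rk V=n,\quad c_1(V)\in\mathscr T,\quad g(x,v)=0,\quad \F(x)+v(x)+s\tau\otimes\Pi_V=0 .
\]

The set $Y$ is compact. Indeed, a limit point solves the same equation with $\Pi_G$ in place of $\Pi_V$, where $G\supseteq V$ is parallel of rank $n$. Suppose that $G\neq V$. Taking traces over $G^\perp$ and over $G\cap V^\perp$, as in \eqref{slope}, shows that $s\tau=2\pi ia^+$ for a rational class $a$. Hence $s=0$, and the limit lies in $Z(g)$. This has just been excluded.

For large $\tau$ there is no point of $Y$ with $s=1$. Taking the trace over $V^\perp$ shows that $\eta$ takes finitely many values, determined by $\mathscr T$. Proposition \ref{bounds}, applied to the bundle $V$ of rank $n\geq2$, bounds $\eta-\tau$ independently of $\tau$. We fix a $\tau$ for which these two facts are incompatible.

Let $\mathscr K$ be the compact set of $x$ with $\rk V\leq n$ and $\norm{\F(x)}_{L^p}\leq C_1$, where $C_1$ is large enough for all solutions considered in this proof. The subset $\mathscr O$ on which $\rk V=n$ and $c_1(V)\in\mathscr T$ is open in $\mathscr K$. Choose a continuous function $\beta:\B_\alpha\to[0,1]$ which equals $1$ on the image of $Y$, and whose support meets $\mathscr K$ in a subset of $\mathscr O$. Add a parameter $s$ acting by $s\tau\otimes\Pi_j$. Replace $g$ by its smash product with $s-\beta(x)$, collapsing values outside $(-1,1)$. The solutions with $\rk V<n$ do not change.

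Suppose that there are solutions $(x_j,v_j)$ with $\rk V=n$ for arbitrarily large $j$. If $\beta(x_j)=0$ then $(x_j,v_j,0)\in Y$, which would give $\beta(x_j)=1$. So the $x_j$ lie in the compact set $\mathscr K\cap\operatorname{supp}\beta$. On this set the continuous functions $\int\tr\Pi_j$ increase to a constant. By Dini's theorem, $\Pi_j-\Pi_V\to0$ in $L^p$ uniformly there. A limit point $(x,v)$ therefore has $(x,v,\beta(x))\in Y$. This forces $\beta(x)=1$, which is impossible. So a large $j$ removes all solutions with $\rk V=n$.
\end{proof}

\subsection{The local model and the link}
We record a stability property. Change $g$ by a uniformly small amount, and change the equation by a uniformly small series of perturbations. Then each reducible solution either satisfies the conditions in (R2) or (R3), or has level zero and $V\cong L_0$ and lies near $Z_1\times Z_2$. This follows from compactness, the convergence of parallel subbundles, and the irreducibility on $V^\perp$ at the points (R1)--(R3).

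By the Stone--Weierstrass theorem we may therefore assume that $g$, on the relevant compact set, is a smooth function of $v$ and of finitely many of the functions \eqref{invariants}. The equations defining $Z(g)$ are then smooth and Fredholm modulo gauge in each level.

Near $Z_1\times Z_2$, the reducible solutions of $\F+v=0$ form a manifold. After a further small change, $g$ cuts out of it a closed oriented submanifold $Z_0$ transversely. Let $B^*$ be the space of irreducible connections of type $\alpha_0$ and level zero. The image of $[Z_0]$ in $H_*(B^*)$ is $\#Z_2\cdot[g_1]$. By \eqref{nonzero} there is a class $\theta\in H^*(B^*)$ with
\[
\langle\theta,[Z_0]\rangle\neq0 .
\]
The Seiberg--Witten components of the points of $Z_0$ lie in contractible neighbourhoods of finitely many configurations. Since $\alpha_0$ is coprime, there is a universal bundle $\E'$ on $B^*\times X$.

We use the equivariant Kuranishi model along $Z_0$; compare \cite[Section 3]{FL1} and \cite{Z1}. The invariant part of the linearised equation is surjective. Choose a complex vector bundle $\Xi\to Z_0$ which surjects onto the cokernels of the remaining part, and let $\mathscr N$ be the bundle of kernels modulo $\Xi$. Then $\rk\mathscr N-\rk\Xi=P$, and the stabiliser acts with weight one on both bundles. Solving the equation modulo $\Xi$ identifies a neighbourhood of $Z_0$ in $Z(g)$ with the quotient by $S^1$ of the zero set of an equivariant map $\mathscr N\to\Xi$, defined near the zero section.

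Fix a small tube around $Z_0$, bounded by a condition on the norm of the $\mathscr N$ coordinate. The solutions on its boundary form a compact set of level zero, with trivial stabilisers. After a small generic perturbation they form a closed manifold $\mathbf L$. Within the configurations with trivial stabiliser, $\mathbf L$ is cobordant to the zero set of a generic section of $\Xi\otimes\mathcal O(1)$ over $\mathbb P(\mathscr N)$. The determinant line of the monopole equation is orientable by \cite{D}, and the normal operator is complex linear. So, up to one overall sign,
\begin{equation}\label{link}
[\mathbf L]=e(\Xi\otimes\mathcal O(1))\cap[\mathbb P(\mathscr N)] .
\end{equation}

Let $\E$ be the universal bundle over the configurations with trivial stabiliser. Over $\mathbb P(\mathscr N)$ it is the sum of a trivial line bundle and $\E'\otimes\mathcal O(\pm1)$. For $1\leq i\leq P-1$, put $\nu_i=c_1(\E_y)$ in case (a), and $\nu_i=c_1(-\ind\dbar_{A,i})$ in case (b). On a fibre of $\mathbb P(\mathscr N)$ this is $\pm r$, respectively $\pm d$, times the hyperplane class. In case (b) this holds because $\dbar_{A,i}$ has index $-d$ on $E'$. Integration over the fibre in \eqref{link} gives
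\[
\langle\nu_1\cdots\nu_{P-1}\,\theta,[\mathbf L]\rangle\neq0 .
\]
The space of irreducible connections is weakly contractible, so the pull-back of $\theta$ is a characteristic class of the family $\E'\otimes\mathcal O(\pm1)$. This family has the same point classes and index classes as $\E$. Lemma \ref{spanning} yields:

\begin{lemma}\label{detect}
There is a product $\Theta$ of $\nu_1,\dots,\nu_{P-1}$, of point classes $c_j(\E_y)$ with $j\leq r$, and of at most $r-1$ index classes of $\E$, such that $\langle\Theta,[\mathbf L]\rangle\neq0$.
\end{lemma}

\subsection{Transversality and the cobordism}
We write each factor of $\Theta$, of degree $2j$ say, as $c_j(-\ind T)$ for a family $T$ of complex Fredholm operators of index $1-j$. The operators are defined in all levels.

For a point class, $T$ is a map $\C^{N-j+1}\to E_y$. Its columns are series of vectors obtained, as in Section \ref{perturbations}, by transporting components of the normalised spinor along a countable dense set of arcs ending at $y$. We use a different point $y$ for each factor. By general position, we choose the arcs of different factors to be disjoint from each other and from the $\Sigma_i$. For $\nu_i$ in case (b), $T$ is $\dbar_{A,i}$ plus a series of terms $\omega\otimes h_a$ and $\omega\otimes\psi_a\psi_b^*$, where the $\omega$ are smooth $(0,1)$-forms on $\Sigma_i$. We call these two sorts of factors \emph{local}. The \emph{support} of a local factor is its union of arcs, or its surface.

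For an index class, we add finite-dimensional spaces to the domain and target of $D_{A\otimes L}$ to make its index $1-j$ in level zero. We then add a series of rank one operators $\langle\,\cdot\,,u\rangle u'$. Here $u$ and $u'$ each consist of a section $\omega\otimes\psi_a$, with $\omega$ smooth, and a constant vector. In level $\ell$ this operator has index $1-j+\ell$.

Finally we add a series of perturbations of both kinds to the monopole equation, and a constant to $g$ near its zero set. In all these series the terms run through a countable set with dense span. The scalar coefficients form an $\ell^1$ space, weighted so that the series converge uniformly with all derivatives, as in \cite{K,Z1}.

Consider, in any level, the solutions with $V=E$, together with a line in $\ker T$ for each operator in some subset of our operators. With the coefficients as variables, the defining equations are transverse. For the monopole equation and for the point and index classes, this holds because the $\psi_a$ span $E$. For $\dbar_{A,i}$ one uses in addition that a non-zero element of the kernel has isolated zeros, by the similarity principle.

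The same is true within the locus of split configurations (R2), if we use only the operators on the surfaces and require each line to lie in the sections of $L_e$ or of $E'$. Indeed, these operators preserve the splitting, and the $h_a$ and $\psi_a\psi_b^*$ span $\End L_e\oplus\End E'$. By the Sard--Smale theorem we can choose small coefficients for which all these spaces are manifolds of the expected dimension, and for which transversality holds on the boundary of the tube.

Let $M$ be the space of solutions of level zero with $V=E$ which lie outside the open tube. It is an oriented manifold of dimension $\deg\Theta+1$ with compact boundary $\mathbf L$. Let $M_\Theta\subseteq M$ be the closed subset on which all the operators $T$ have non-zero kernel.

\begin{lemma}\label{cutdown}
The set $M_\Theta$ is compact.
\end{lemma}
\begin{proof}
Let a sequence in $M_\Theta$ converge away from $S$ to a solution $x$ of level $\ell\geq\abs S$. The supports of the local factors are disjoint, so at most $\ell$ of them meet $S$. For the others the operators converge in norm, and so they have a kernel at $x$.

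The operators of all the index classes have a kernel at $x$ as well. To see this, normalise kernel elements in $L^2$. The Weitzenb\"ock formula and the $L^p$ bound on $F_A^+$ bound their covariant derivatives in $L^2$. So they are bounded in $L^4$, and no $L^2$ mass is lost at $S$. The limit is non-zero and of class $L^2_1$. It solves the limiting equation on $X\setminus S$, and hence on $X$.

Suppose that $V(x)=E$ and $\ell\geq1$. Each lost local condition has codimension at most $2r$. Each of the at most $r-1$ index conditions loses $2\ell$ in codimension. So $x$ lies in the image of a manifold of dimension at most
\[
1-(4r+2)\ell+2r\ell+2(r-1)\ell=1-4\ell<0 ,
\]
which is impossible.

Suppose that $x$ is as in (R2). Since $e\cdot\Sigma=-d$, the operators on the surfaces have index zero on both $L_e$ and $E'$. So each condition has codimension two. The Seiberg--Witten factor has dimension zero. By \eqref{dimension}, $x$ lies in the image of a manifold of dimension at most
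\[
2\Delta(\alpha_e)-4r\ell-2(P-1-\ell)<0 ,
\]
which is again impossible.

Points as in (R3) are excluded by the choice of $\delta$. All other reducibles lie in the interior of the tube. So $x$ has level zero and belongs to $M_\Theta$.
\end{proof}

Where an operator $T$ of index $1-j$ is injective, $-\ind T$ is a vector bundle of rank $j-1$, and so $c_j(-\ind T)$ vanishes. Hence $\Theta|_M$ comes from $H^*(M,M\setminus M_\Theta)$. By Lemma \ref{cutdown} it comes from a class with compact support. Therefore $\langle\Theta,[\partial M]\rangle=0$. This contradicts Lemma \ref{detect}, and proves Theorem \ref{cobordism}. \qed

\section{The main Theorems and their proofs}

\begin{theorem}\label{existence}
Let $X$ be a closed connected oriented four-manifold with $H_1(X;\Z)=0$, $b^+\geq2$ and $b^-\geq1$. Suppose that $X$ has Seiberg--Witten simple type and at least one basic class. Let $N\geq1$, and let $w\in H^2(X;\Z)$ be divisible by no prime factor of $N$. Then there is an integer $c$ such that, for every generic metric, the type $(N,w,c)$ is not null. In particular, every generic metric has an instanton of rank $N$ with $c_1=w$ and $c_2\leq c$.
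\end{theorem}

\begin{theorem}\label{flat}
Let $Y$ be a closed connected oriented three-manifold, $N\geq2$ and $w\in H^2(Y;\Z/N)$. There is a homomorphism $\pi_1(Y)\to PU(N)$ whose obstruction to lifting to $SU(N)$ is $w$ if and only if $w$ vanishes on every embedded two-sphere.
\end{theorem}

\begin{theorem}\label{knots}
Let $K$ be a knot in an integral homology three-sphere which does not bound an embedded disc, and let $N\geq2$. Then the fundamental group of its complement has a representation in $SU(N)$ with non-abelian image which sends a meridian to a scalar multiple of the matrix \eqref{clock}.
\end{theorem}

\subsection{Sketch of proof}
For Theorem \ref{existence} we move $\xi$ far out in a direction of negative square. Then $P$ is positive and only one extremal basic class contributes reducibles, so Theorem \ref{cobordism}(a) applies. Theorem \ref{flat} follows by embedding $Y$ in a symplectic four-manifold and stretching the neck.

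For Theorem \ref{knots} we stretch along a closed three-manifold which contains the knot exterior. If all the representations in question were abelian, each of the $P-1$ surfaces in Theorem \ref{cobordism}(b) would need energy $1/N$. This would give $\Delta(\alpha)\geq2(P-1)$, which contradicts \eqref{step} when $k\cdot\xi$ is large.

\subsection{Proof of Theorem \ref{existence}}
We use induction on $N$. The case $N=1$ was noted in Section \ref{nullsection}. Let $N=r+1$, and choose $\xi_1\equiv w\pmod N$ which is divisible by no prime factor of $r$. By induction there is a number $\Delta_0$ with the following property. For each generic metric, the least discriminant of a non-null type of rank $r$ with first Chern class $\xi_1$ modulo $r$ lies in $[0,\Delta_0]$.

Choose an integral class $\lambda$ with $\lambda^2<0$ which takes distinct values on the basic classes. Let $k=c_1(\mathfrak s)$ be the basic class with the least value. Then $e\cdot\lambda>0$ for all essential $e\neq0$. Put $\xi=\xi_1+mrN\lambda$. For a given metric, let $c$ be the least integer for which $\alpha_0=(r,\xi,c)$ is not null, so that $0\leq\Delta(\alpha_0)\leq\Delta_0$.

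By \eqref{P} and \eqref{neighbour}, we can fix a large $m$, independently of the metric, such that $P\geq1$ and $\Delta(\alpha_e)<0$ for all essential $e\neq0$. By Theorem \ref{cobordism}(a), the type $\alpha=(N,\xi,c)$ is not null. Its discriminant is bounded independently of the metric, by \eqref{P} and \eqref{step}. Since $\xi\equiv w\pmod N$, the theorem follows from the properties of nullity listed in Section \ref{nullsection}. \qed

\subsection{Proof of Theorem \ref{flat}}
We need the following known result.

\begin{proposition}[{\cite[Proposition 15 and its proof]{KM1}}]\label{embedding}
Let $Y$ be a closed connected oriented irreducible three-manifold with $b_1(Y)>0$. Then $[-1,1]\times Y$ embeds in a closed symplectic four-manifold $X$ with $H_1(X;\Z)=0$ and $b^+\geq2$, such that $H^2(X;\Z)\to H^2(Y;\Z)$ is onto. If $\Sigma\subset Y$ is a connected non-separating surface of genus at least two which minimises the Thurston norm in its class, one can arrange that the surfaces $\{t\}\times\Sigma$ are symplectic.
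\end{proposition}

We recall the ingredients. Gabai \cite{Ga} provides a taut foliation, which in the second situation is smooth and has $\Sigma$ as a leaf. By Eliashberg and Thurston \cite{ET}, $[-1,1]\times Y$ has a symplectic form which is positive on the leaves and has weakly convex boundary. If the foliation is not smooth along a torus leaf, this step is supplied by \cite{Bo,KR}. The caps come from \cite{E,Et}, and their homology is arranged in \cite{KM1}. By Taubes \cite{T1,T2}, a closed symplectic four-manifold with $b^+\geq2$ has simple type, and its canonical class is basic.

The condition in Theorem \ref{flat} is clearly necessary. For the converse we may treat the prime summands of $Y$ separately. The class $w$ has an integral lift, because $H^3(Y;\Z)$ is torsion-free. On $S^1\times S^2$ we have $w=0$. If $b_1(Y)=0$, the sum of a flat line bundle and a trivial bundle realises $w$.

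In the remaining case take $X$ from Proposition \ref{embedding}, and extend an integral lift of $w$ over $X$. Blow up a point away from $Y$ and add the exceptional class, so that the extension becomes primitive. Choose generic metrics with necks $[-n,n]\times Y$ on which they differ from a fixed product metric by an amount that tends to zero in $C^\infty$. Theorem \ref{existence} gives instantons of uniformly bounded energy for these metrics. There are segments of the neck of fixed length on which the energy tends to zero. By Uhlenbeck's theorem, a subsequence of the $PU(N)$ connections converges on these segments to a flat connection. Its obstruction class is $w$. \qed

\subsection{A four-manifold associated to a knot}
Let $K$ be as in Theorem \ref{knots}. Removing the closed connected summands of its exterior replaces the knot group by a quotient, so we may assume that the exterior is irreducible. Let $F$ be a torus with a disc removed. Following \cite{KM2}, form $Y$ by gluing $F\times S^1$ to the exterior, with $\partial F$ going to the longitude and $S^1$ to the meridian. This manifold is irreducible, and it has a map to $T^3$ which is an isomorphism on homology.

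Let $\Sigma\subset Y$ be the union of $F$ and a Seifert surface of minimal genus. It has genus $\gamma\geq2$. It minimises the Thurston norm, because the norm is additive across the incompressible gluing torus. Let $T\subset Y$ be the product of a non-separating curve in $F$ with $S^1$. Put $d=2\gamma-2$.

\begin{lemma}\label{manifold}
The manifold $Y$ embeds in a closed symplectic four-manifold $X$ with $H_1(X;\Z)=0$ and $b^\pm\geq2$, such that:
\begin{enumerate}
\item the map $H^2(X;\Z)\to\Z^2$, $a\mapsto(a\cdot\Sigma,a\cdot T)$, is onto;
\item every basic class $k$ satisfies $k\cdot T=0$ and $k\cdot\Sigma=\pm d$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $X_0$ be given by Proposition \ref{embedding}, and let $X^\circ$ be the complement of a small neighbourhood of $\Sigma'=\{\frac12\}\times\Sigma$. Statement (1) holds in $X_0$. So there is a surface in $X^\circ$ which has intersection number $1$ with $T$, and there is a connected surface $S_0\subset X_0$ which meets $\Sigma'$ once, transversely and positively. In particular $H_1(X^\circ;\Z)=0$.

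Let $C_h$ be a surface of genus $h$, with standard curves $\delta_1,\dots,\delta_{2h}$. Let $a_i,b_i$ be standard curves on $\Sigma$. Form the symplectic sum \cite{Go} of $X_0$ and $\Sigma\times C_h$ along $\Sigma'$. Its first homology is freely generated by the $\delta_j$. By the Mayer--Vietoris sequence, its rational second homology is the orthogonal sum of three subspaces:
\begin{itemize}
\item the span $U_1$ of $H_2(X^\circ)$ and the surface $S=S_0\#C_h$;
\item the span $U_2$ of the tori $a_i\times\delta_j$ and $b_i\times\delta_j$ with $i\geq2$;
\item the span $U_3$, of dimension $4h$, of the tori $a_1\times\delta_j$ and $b_1\times\delta_j$.
\end{itemize}

Make the Lagrangian tori $a_1\times\delta_j$ disjoint by using parallel copies of $a_1$. On each of them perform a Luttinger surgery \cite{ADK} in the direction $\delta_j$, and call the resulting symplectic manifold $X$. The meridians of these tori bound punctured dual tori, so the surgeries kill the $\delta_j$ and $H_1(X;\Z)=0$. The Euler characteristic is unchanged, so $b_2$ drops by $4h$. The surfaces spanning $U_1$ and $U_2$ can be chosen away from the surgeries, and the intersection form on their span is non-degenerate. Hence $H_2(X;\Q)=U_1\oplus U_2$. Statement (1) and the inequalities $b^\pm\geq2$ follow.

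We use the adjunction inequality for manifolds of simple type with $b^+\geq2$. It states that $\abs{k\cdot u}+u^2\leq2g(u)-2$ for every basic class $k$ and every connected embedded surface $u$ of genus $g(u)\geq1$; see \cite{OS}, which includes the case $u^2<0$. It shows that $k\cdot T=0$, that $\abs{k\cdot\Sigma}\leq d$, and that $k\in U_1$.

In the following estimates the constants do not depend on $h$. The space $U_1$ has a fixed finite set of generators, with a fixed intersection matrix. Write $k=k'+(k\cdot S)\Sigma$. Then $k'\cdot S=0$, and adjunction bounds $k'$ on the generators coming from $X^\circ$. So $k'^2=O(1)$. Adjunction also gives $\abs{k\cdot S}\leq2h+O(1)$. By simple type,
\[
4hd+O(1)=2\chi(X)+3\operatorname{sign}(X)=k^2=2(k\cdot S)(k\cdot\Sigma)+O(1).
\]
For large $h$ this forces $\abs{k\cdot\Sigma}=d$.
\end{proof}

\subsection{Proof of Theorem \ref{knots}}
Let $X$ be as in Lemma \ref{manifold}, and put $r=N-1$.

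\emph{Choice of the type.} Since $b^-\geq2$, there are integral classes $\lambda$ with $\lambda\cdot\Sigma=0$ and $\lambda^2<0$. Two distinct basic classes with value $d$ on $\Sigma$ cannot differ by a rational multiple of $\Sigma$, because they have the same square. So we can choose $\lambda$ to take distinct values on these classes. Let $k=c_1(\mathfrak s)$ be the one with the least value. After adding a multiple of $\Sigma$ to $\lambda$, we also have $k\cdot\lambda>0$. Every essential $e\neq0$ now satisfies $e\cdot T=0$, and either $e\cdot\Sigma=-d$ or $e\cdot\lambda>0$.

Choose $\xi_1$ with $\xi_1\cdot\Sigma=-Nd$ and $\xi_1\cdot T=1$, and put $\xi=\xi_1+mrN\lambda$. For a given generic metric, let $c$ be the least integer for which $\alpha_0=(r,\xi,c)$ is not null. By Theorem \ref{existence}, $\Delta(\alpha_0)$ is bounded independently of $m$ and of the metric. Evaluation on $T$ shows that $\alpha$, and $\alpha_e$ for essential $e$, are coprime.

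By \eqref{P}, the number $P$ grows like a positive multiple of $m^2$. By \eqref{neighbour}, $\Delta(\alpha_e)=O(m)$ for essential $e$, and it is negative for large $m$ if $e\cdot\lambda>0$. Moreover $k\cdot\xi\to+\infty$. So we can fix $m$, independently of the metric, such that the numerical hypotheses of Theorem \ref{cobordism}(b) hold and, by \eqref{step},
\begin{equation}\label{small}
\Delta(\alpha)<2(P-1).
\end{equation}

\emph{Flat connections.} Let $\rho:\pi_1(Y)\to PU(N)$ have obstruction class $\xi|_Y\bmod N$. The meridian is one of two generators of $\pi_1(T)$. Since $\xi\cdot T\equiv1\pmod N$, lifts of their images commute up to a primitive $N$-th root of unity. So these lifts act irreducibly on $\C^N$, and they are unique up to scalars and conjugation. In particular the lift of the meridian is conjugate to a multiple of \eqref{clock}. On the knot group, $\rho$ lifts to $SU(N)$, as the exterior has no second cohomology. It suffices to find a $\rho$ for which this lift is non-abelian.

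Suppose that there is none. Then every $\rho$ factors through $H_1(Y)=\Z^3$. The obstruction class prescribes all commutators of lifts. By Schur's lemma, the lift of the third generator is a scalar multiple of a prescribed word in the other two. So there is a single conjugacy class of such $\rho$, and it has finite image. This has two consequences.

First, a non-flat anti-self-dual connection of finite energy in the corresponding $PU(N)$ bundle on $\R\times Y$ has $\kappa\geq1/N$. Indeed, along suitable sequences of slices it converges at both ends to the unique flat connection. So $\kappa$ is the instanton number of a $PU(N)$ bundle on $S^1\times Y$. This manifold has torsion-free cohomology and an even intersection form. Hence the bundle lifts to $U(N)$, its discriminant is even, and $\kappa\in\frac1N\Z$.

Second, since $\xi\cdot\Sigma\equiv0\pmod N$, every lift of $\rho|_{\pi_1(\Sigma)}$ to $SU(N)$ has finite abelian image. So it is a sum of flat line bundles of finite order. Fix a complex structure on $\Sigma$. Choose a line bundle $G$ of degree $\gamma-1$ which avoids the countably many translates of the theta divisor by torsion points. Then the $\dbar$ operator on the tensor product of $G$ with any such lift is invertible.

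\emph{Stretching the neck.} Take a sequence of generic metrics with necks along $Y$ of length tending to infinity, as in the proof of Theorem \ref{flat}. After passing to a subsequence, $\alpha$ and $P$ are constant. Put $\Sigma_i=\{t_i\}\times\Sigma$ for $1\leq i\leq P-1$, where the distances of the $t_i$ from each other and from the ends of the neck tend to infinity.

For each metric, all instantons of type $\alpha$ have the same determinant connection up to gauge, because $H_1(X;\Z)=0$. Its restriction to $\Sigma_i$ has degree $-Nd$. Choose an $N$-th root $J_i$ of this restriction, and put $G_i=G\otimes J_i^{-1}$. Thus $\dbar_{A,i}$ is coupled to $G$ and to an $SU(N)$ lift of the projective connection.

Theorem \ref{cobordism}(b) gives an instanton $A_n$ for each metric. After passing to a subsequence, the level $\ell$ is constant, and $\dbar_{A_n,i}$ has a kernel for a fixed set of at least $P-1-\ell$ indices $i$. For each of these, centre the neck at $t_i$ and take an Uhlenbeck limit of the $PU(N)$ connections on $\R\times Y$. If there were no bubbling and the limit were flat, then $\dbar_{A_n,i}$ would be invertible for large $n$, by the choice of $G$. So each of these indices accounts for energy at least $1/N$, in disjoint parts of the neck. By \eqref{chernweil},
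\[
\frac{\Delta(\alpha)}{2N}-\ell\ \geq\ \frac{P-1-\ell}{N}.
\]
Hence $\Delta(\alpha)\geq2(P-1)$, which contradicts \eqref{small}. \qed

\section{Perspectives}

\subsection{Branched covers}
One motivation for the question in \cite{DX} is the following consequence. The projectivisation of the representation in Theorem \ref{knots} kills the $N$-th power of the meridian, and its image is not cyclic. So the $N$-fold cyclic branched cover of a non-trivial knot is not simply connected. This is known from the solution of the Smith conjecture, and Theorem \ref{knots} gives a gauge-theoretic proof for every $N$.

\subsection{Higher rank invariants}
Our argument detects instantons, but it does not count them. In particular it does not give the formula which is expected to express Kronheimer's invariants through Seiberg--Witten invariants \cite{K,Z2}. Such a formula would require the contributions of basic classes in positive levels, which we have avoided. It would also be interesting to know whether the representations of Theorem \ref{knots} can be chosen irreducible when $N$ is prime.

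\begin{thebibliography}{FKLM}
\bibitem[AB]{AB} M. F. Atiyah, R. Bott, \emph{The Yang--Mills equations over Riemann surfaces}, Philos. Trans. Roy. Soc. London A 308 (1983).
\bibitem[ADK]{ADK} D. Auroux, S. K. Donaldson, L. Katzarkov, \emph{Luttinger surgery along Lagrangian tori and non-isotopy for singular symplectic plane curves}, Math. Ann. 326 (2003).
\bibitem[Bo]{Bo} J. Bowden, \emph{Approximating $C^0$-foliations by contact structures}, Geom. Funct. Anal. 26 (2016).
\bibitem[DIS]{DIS} A. Daemi, N. Iida, C. Scaduto, \emph{Rank three instantons, representations and sutures}, preprint (2024).
\bibitem[DX]{DX} A. Daemi, Y. Xie, \emph{Sutured manifolds and polynomial invariants from higher rank bundles}, Geom. Topol. 24 (2020).
\bibitem[D]{D} S. K. Donaldson, \emph{The orientation of Yang--Mills moduli spaces and 4-manifold topology}, J. Differential Geom. 26 (1987).
\bibitem[DK]{DK} S. K. Donaldson, P. B. Kronheimer, \emph{The geometry of four-manifolds}, Oxford University Press, 1990.
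\bibitem[E]{E} Y. Eliashberg, \emph{A few remarks about symplectic filling}, Geom. Topol. 8 (2004).
\bibitem[ET]{ET} Y. Eliashberg, W. Thurston, \emph{Confoliations}, Amer. Math. Soc., 1998.
\bibitem[Et]{Et} J. Etnyre, \emph{On symplectic fillings}, Algebr. Geom. Topol. 4 (2004).
\bibitem[FKLM]{FKLM} P. Feehan, P. Kronheimer, T. Leness, T. Mrowka, \emph{$PU(2)$ monopoles and a conjecture of Mari\~no, Moore, and Peradze}, Math. Res. Lett. 6 (1999).
\bibitem[FL1]{FL1} P. Feehan, T. Leness, \emph{$PU(2)$ monopoles and links of top-level Seiberg--Witten moduli spaces}, J. Reine Angew. Math. 538 (2001).
\bibitem[FL2]{FL2} P. Feehan, T. Leness, \emph{Superconformal simple type and Witten's conjecture}, Adv. Math. 356 (2019).
\bibitem[Ga]{Ga} D. Gabai, \emph{Foliations and the topology of 3-manifolds}, J. Differential Geom. 18 (1983).
\bibitem[Go]{Go} R. Gompf, \emph{A new construction of symplectic manifolds}, Ann. of Math. 142 (1995).
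\bibitem[KR]{KR} W. Kazez, R. Roberts, \emph{$C^0$ approximations of foliations}, Geom. Topol. 21 (2017).
\bibitem[K]{K} P. B. Kronheimer, \emph{Four-manifold invariants from higher-rank bundles}, J. Differential Geom. 70 (2005).
\bibitem[KM1]{KM1} P. B. Kronheimer, T. S. Mrowka, \emph{Witten's conjecture and Property P}, Geom. Topol. 8 (2004).
\bibitem[KM2]{KM2} P. B. Kronheimer, T. S. Mrowka, \emph{Knots, sutures, and excision}, J. Differential Geom. 84 (2010).
\bibitem[M]{M} T. Mochizuki, \emph{Donaldson type invariants for algebraic surfaces}, Lecture Notes in Math. 1972, Springer, 2009.
\bibitem[OT]{OT} C. Okonek, A. Teleman, \emph{Quaternionic monopoles}, Comm. Math. Phys. 180 (1996).
\bibitem[OS]{OS} P. Ozsv\'ath, Z. Szab\'o, \emph{The symplectic Thom conjecture}, Ann. of Math. 151 (2000).
\bibitem[PT]{PT} V. Pidstrigach, A. Tyurin, \emph{Localisation of the Donaldson's invariants along Seiberg--Witten classes}, arXiv:dg-ga/9507004.
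\bibitem[T1]{T1} C. H. Taubes, \emph{The Seiberg--Witten invariants and symplectic forms}, Math. Res. Lett. 1 (1994).
\bibitem[T2]{T2} C. H. Taubes, \emph{$SW\Rightarrow Gr$: from the Seiberg--Witten equations to pseudo-holomorphic curves}, J. Amer. Math. Soc. 9 (1996).
\bibitem[U1]{U1} K. Uhlenbeck, \emph{Connections with $L^p$ bounds on curvature}, Comm. Math. Phys. 83 (1982).
\bibitem[U2]{U2} K. Uhlenbeck, \emph{The Chern classes of Sobolev connections}, Comm. Math. Phys. 101 (1985).
\bibitem[Z1]{Z1} R. Zentner, \emph{A vanishing result for a Casson-type instanton invariant}, arXiv preprint (2009).
\bibitem[Z2]{Z2} R. Zentner, \emph{On higher rank instantons \& the monopole cobordism program}, arXiv:0911.5146.
\end{thebibliography}
\end{document}
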